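\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\DeclareMathOperator{\Vol}{Vol} \DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dvs}{div} \DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Spec}{Spec} \DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\gr}{gr}
\newcommand{\C}{\mathbb{C}} \newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}} \newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m} \newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Volume and geometric genus]{On the Volume and the Geometric Genus of Isolated Singularities}
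\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Noether type inequality
$\Vol(X,0)\geqslant c_n(p_g-1)^n/p_g^{\,n-1}$ for isolated Gorenstein
singularities of any dimension $n\geqslant2$. For $n=2,3,4$ it holds
with $c_n=1$, $1/42$, $1/1806^2$, and it is then optimal for every
value $p_g\geqslant 2$ of the geometric genus. We also describe the
singularities attaining equality in dimensions three and four.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,0)$ be a normal isolated singularity of dimension
$n\geqslant2$. Boucksom, de Fernex and Favre \cite{BdFF} attach to it
a volume $\Vol(X,0)$, which extends an invariant of Wahl \cite{Wahl}.
For a Gorenstein singularity the volume vanishes exactly in the log
canonical case. Otherwise it is bounded below by a positive constant
depending only on $n$. This is due to Ganter \cite{Gan} for surfaces
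and to Zhang \cite[Theorem 1.1]{Zha} in general. Zhang's constant comes
from \cite{HMX}. It is not explicit, and it does not see how far $X$ is
from being log canonical. The classical measure of this is the
geometric genus $p_g$, which suggests two questions:

\begin{description}
\item[Question A] Must the volume of an isolated Gorenstein
singularity grow with its geometric genus?
\item[Question B] What is the smallest volume for a given geometric
genus, and which singularities attain it?
\end{description}

We answer Question A with a bound that grows linearly.

\begin{theorem}(See Theorem \ref{main})
For every $n\geqslant2$ there is $c_n>0$ such that each isolated
Gorenstein singularity of dimension $n$ with $p_g\geqslant2$ satisfies
$$\Vol(X,0)\geqslant c_n\frac{(p_g-1)^n}{p_g^{\,n-1}}.$$
\end{theorem}

Zhang's constant is governed by projective pairs of dimension $n-1$,
whereas $c_n$ involves only pairs of dimension at most $n-2$. This
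allows us to find the optimal bound up to dimension four. Let $s_0=2$,
$N_k=s_0\cdots s_k$ and $s_{k+1}=N_k+1$. Thus $s_k=2,3,7,43,\ldots$ is
Sylvester's sequence, and $N_1=6$, $N_2=42$, $N_3=1806$.

\begin{theorem}(See Theorems \ref{main} and \ref{extremal})\label{intro2}
Let $p\geqslant 2$. The minimal volume of an isolated Gorenstein
singularity with $p_g=p$ is
$$\frac{(p-1)^2}{p},\qquad \frac{(p-1)^3}{42\,p^2},\qquad
\frac{(p-1)^4}{1806^2\,p^3}$$
in dimension $n=2,3,4$ respectively. It is attained by
$$x_0^{s_0}+\cdots+x_{n-1}^{s_{n-1}}+x_n^{pN_{n-1}}=0.$$
For $n=3,4$, the singularities attaining it are exactly the
hypersurfaces whose equation has an initial form with these weights
and this degree, defining a cone that is normal and log canonical
outside the origin.
\end{theorem}

The method also applies to the plurigenera $\delta_m$ of Watanabe
\cite{Wat}, of which $p_g=\delta_1$ is the first.

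\begin{theorem}(See Corollary \ref{pluri})
There is a constant $C_n$ such that
$\delta_m\leqslant 1+C_nm^n\Vol(X,0)$ for all $m\geqslant 1$ and all
isolated Gorenstein singularities of dimension $n$.
\end{theorem}

Koll\'ar's conjecture on the minimal volume of pairs with standard
coefficients (see \cite{TotW}) would extend the formula for the minimum
in Theorem \ref{intro2} to all $n$. It would also give $N_n^{1-n}$ as
the best constant in Zhang's theorem. We need the surface case of this
conjecture and know no published proof, so we prove it in Theorem
\ref{surfaces}; see \cite{Kol94,LS} for related results. We do not
determine the best $c_n$ for $n\geqslant5$, nor the minimal positive
volume for $p_g=1$ and $n\geqslant4$. For $n=4$ we obtain the expected
bound $N_4^{-3}$ whenever $\delta_{1806}\geqslant2$.

The proof degenerates $X$ to a union of cones along the filtration
given by its log canonical modification. The use of this modification
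and of adjunction is Zhang's, and such filtered degenerations were
studied by Tomari and Watanabe \cite{TW}. On each cone we adapt the
fibration arguments used for Noether inequalities of projective
varieties \cite{CJ,CCJ}. The proof of Theorem \ref{surfaces} adapts
Nikulin's bound for non-symplectic automorphisms of K3 surfaces
\cite{Nik}.

\section{Preliminaries}

We work over $\C$ and use the terminology of \cite{KM}. Of the
Gorenstein condition we use only that $K_X$ is Cartier.

\subsection{Pairs}

A \textbf{pair} $(Y,B)$ is a normal variety with an effective
$\Q$-divisor such that $K_Y+B$ is $\Q$-Cartier. A coefficient is
\textbf{standard} if it is $1$ or $1-1/m$ for an integer
$m\geqslant1$. The \textbf{log order} of a rational top form along a
divisor over $Y$ is its order of vanishing plus one. In a finite
extension it is multiplied by the ramification index.

\begin{lemma}\label{adj}
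Let $(Y,S+B)$ be a pair, where $S$ is a prime divisor not contained in
$B$. Let $\Diff\geqslant0$ be the different on the normalization
$S^\nu$.
\begin{enumerate}
\item The pair is lc (resp.\ plt) near $S$ if and only if
$(S^\nu,\Diff)$ is lc (resp.\ klt). In the plt case $S$ is normal. If
the pair is lc and $B$ is reduced, then $\Diff$ has standard
coefficients.
\item If a prime divisor of $S^\nu$ has coefficient $<1$ in $\Diff$,
then the generic point of its image is a normal point of $S$ that does
not lie on $\lfloor B\rfloor$.
\item If $B=0$, $S$ is Cartier and the pair is lc, then $S$ is $S_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), see \cite[Chapter 4]{Kol13}. Part (2) is the plt statement
for one analytic branch of $S$ on a transversal surface. For (3), see
\cite[7.20 and 7.21]{Kol13}.
\end{proof}

\begin{theorem}\label{known}
\begin{enumerate}
\item Let $(Y,B)$ be lc, $f:Y\to X$ projective, and $D$ a $\Q$-Cartier
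Weil divisor with $D-(K_Y+B)$ $f$-ample. Then $R^if_*\cO_Y(D)=0$ for
$i>0$.
\item Nef and big $\Q$-divisors $P\leqslant Q$ of the same volume are
equal.
\item Let $\pi:W\to W_0$ be a projective birational morphism of normal
varieties, with $(W,B)$ log smooth and lc. Suppose that over an open
set $W_0^\circ$ the divisor $K_W+B$ is $\Q$-linearly equivalent to an
effective exceptional divisor, and that every stratum of
$\lfloor B\rfloor$ meets $\pi^{-1}(W_0^\circ)$. Then $(W,B)$ has a log
canonical model over $W_0$.
\item Let $(W,B)$ be projective and lc, with $K_W+B$ big. If the
augmented base locus of $K_W+B$ contains no lc center, then the log
canonical ring is finitely generated.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite[Theorem 1.7]{Fuj} for (1), \cite{FKL} for (2),
\cite[Theorem 1.8]{Bir} with \cite[Theorem 1.1]{HX} for (3), and
\cite[Theorem 1.1]{BH} for (4).
\end{proof}

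\subsection{Minimal volumes}

A \textbf{standard pair} is a projective lc pair $(V,D)$ with standard
coefficients and $K_V+D$ ample. For $k\geqslant2$, let $v_k$ be the
least volume $(K_V+D)^{k-1}$ of a standard pair of dimension $k-1$. It
exists and is positive by \cite[Theorem 1.3]{HMX}. We put $v_0=v_1=1$.
Koll\'ar's conjecture says that $v_k=N_k^{1-k}$. We will also use the
rings
$$\Lambda_k=\C[x_0,\ldots,x_k]/(x_0^{s_0}+\cdots+x_k^{s_k}),
\qquad \deg x_i=N_k/s_i.$$

The case of curves is classical. A standard curve of degree $<1/6$ is
$\PP^1$ with three points of coefficients $1-1/m_i<1$. If the degree
is $<1/22$, then $(m_1,m_2,m_3)$ is $(2,3,7)$ or $(2,3,8)$. We have
$v_2=1/42$. This value is attained only by $(2,3,7)$, whose log
canonical ring is $\Lambda_2$.

\subsection{Log canonical modification}\label{lcmod}

Let $X$ be affine and smooth outside $0$, and let $\omega$ generate
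$\cO_X(K_X)$. The \textbf{plurigenus} $\delta_m$ is the colength of the
ideal of functions $g$ such that $v(g)+mA_X(v)>0$ for all divisorial
valuations $v$ centered at $0$. Here $A_X$ is the log discrepancy. We
have $p_g=\delta_1$, and $\delta_m\leqslant1$ if $X$ is lc.

Suppose that $X$ is not lc. Let $f:Y\to X$ be its log canonical
modification \cite{OX}, with reduced exceptional divisor $E=\sum E_i$.
Then $(Y,E)$ is lc, $E=f^{-1}(0)$, and
$$\dvs(\omega)+E=-A,\qquad A=\sum a_iE_i,$$
where the $a_i$ are positive integers and $-A$ is $f$-ample. Put
$$\ord(g)=\min_i\frac{\ord_{E_i}(g)}{a_i},\qquad
\fa_\lambda=\{g:\ord(g)\geqslant\lambda\},\qquad
\gr=\bigoplus_{\lambda\geqslant0}\fa_\lambda/\fa_{>\lambda}.$$
The ring $\gr$ is reduced, because $\ord(g^k)=k\ord(g)$. By
\cite[Theorem 3.2]{Zha} we have $\Vol(X,0)=-(-A)^n$. Also
$A_X(v)\geqslant -v(A)$ for all $v$, with equality for
$v=\ord_{E_i}$. Hence
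\begin{equation}\label{volgr}
\Vol(X,0)=\lim_{\lambda\to\infty}
\frac{\dim\gr_{\leqslant\lambda}}{\lambda^n/n!},
\qquad \delta_m=\dim\gr_{\leqslant m}.
\end{equation}

\section{Canonical Cones}

\begin{definition}
Let $R$ be a normal finitely generated domain of dimension
$n\geqslant1$, graded by $\Q_{\geqslant0}$, with $R_0=\C$. Let
$Z=\Spec R$, with vertex $o$. A \textbf{canonical cone} is a triple
$(Z,C,\omega)$ such that:
\begin{enumerate}
\item $C$ is a reduced invariant divisor on $Z\setminus o$, and
$(Z\setminus o,C)$ is lc;
\item $\omega$ is a homogeneous rational $n$-form of degree $-1$
generating $\cO(K_Z+C)$ on $Z\setminus o$.
\end{enumerate}
Its volume is
$\Vol(Z)=\lim_{\lambda\to\infty} n!\dim R_{\leqslant\lambda}/\lambda^n$.
\end{definition}

The group generated by the degrees of $R$ contains $\deg\omega$, so it
is $\frac1a\Z$ for an integer $a\geqslant1$. As an example,
$\Spec\Lambda_k$ for $k\geqslant2$ is a canonical cone of volume
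$N_k^{1-k}$.

\begin{lemma}\label{dictionary}
A canonical cone of dimension $n$ has volume at least $v_n$.
Conversely, the log canonical ring of a standard pair $(V,D)$ defines a
canonical cone of the same volume. If $(V,D)$ is klt, then this cone
has $C=0$ and is klt outside $o$.
\end{lemma}

\begin{proof}
This is the usual dictionary for Seifert bundles
\cite[Section 9.3]{Kol13}. Let $V=\Proj R$. For $M$ sufficiently
divisible, $(Z\setminus o)/\mu_M$ is a $\Gm$-torsor over $V$. Let $m_S$
be the ramification index of this quotient over a prime divisor
$S\subset V$. Define $D$ by giving $S$ the coefficient $1$ if its
preimage lies in $C$, and $1-1/m_S$ otherwise. Then $K_Z+C$ is the
pullback of $K_V+D$. So $(V,D)$ is lc or klt exactly when
$(Z\setminus o,C)$ is. The form $\omega^M$ identifies $M(K_V+D)$ with
the polarization given by $R_M$. Therefore $\Vol(Z)=a(K_V+D)^{n-1}$.
For $R=\bigoplus H^0(V,\lfloor m(K_V+D)\rfloor)$, the construction
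returns $(V,D)$ with $a=1$.
\end{proof}

For $n\geqslant2$ we compactify $Z$ as $\bar Z=\Proj R[t]$, with
$\deg t=1/a$. Let $H=(t=0)$ and $L=aH$. Then $L$ is ample,
$H^0(\lfloor dL\rfloor)=R_{\leqslant d}$ and $L^n=\Vol(Z)$. The form
$t^a\omega\wedge dt/t$ on $Z\times\mathbb{A}^1$ is $\Gm$-invariant, and
$\Gm$ acts freely in codimension one. Hence
\begin{equation}\label{compact}
\dvs(\omega)+\bar C+H=L,\quad\text{and $(\bar Z,\bar C+H)$ is lc
outside $o$.}
\end{equation}
We also write $L$ for its pullbacks. ``At infinity'' means over $H$.

\begin{proposition}\label{degen}
In the setting of Section \ref{lcmod}, let $X_1,\ldots,X_r$ be the
components of $X_0=\Spec\gr$. They correspond to the components of $E$.
\begin{enumerate}
\item The normalization $Z_i$ of $X_i$ is a canonical cone of dimension
$n$. Its boundary $C_i$ consists of the divisors lying over the
singular locus of $X_0$.
\item $\Vol(X,0)=\sum\Vol(Z_i)$.
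\item Starting from any component, we can order the components so that
each $X_i$ with $i\geqslant2$ meets an earlier one in dimension $n-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $N$ be the least common multiple of the $a_i$, and let
$\mathcal{X}=\Spec\bigoplus_{k\in\Z}\fa_{k/N}t^{-k}$, with
$\deg t=-1/N$. This is a normal variety in which $X_0$ is the Cartier
divisor $t=0$. As $-A$ is $f$-ample,
$$\mathcal{Y}=\Spec_Y\bigoplus_{k\in\Z}\cO_Y(-\lceil kA/N\rceil)t^{-k}$$
is an open subset of $\mathcal{X}$ that meets $X_0$ in
$X_0\setminus o$.

For $M$ sufficiently divisible, $\mathcal{Y}/\mu_M$ is a $\Gm$-torsor
over $Y$, and the quotient map ramifies only over $E$. So
$K_{\mathcal{Y}}+X_0$ is the pullback of $K_Y+E$, and
$(\mathcal{Y},X_0)$ is lc. The pullback of $A$ is $\dvs(t^N)$. Hence
$t^N\omega\wedge dt/t$, which has degree $-1$, generates
$\cO(K_{\mathcal{Y}}+X_0)$. We take its residue on $Z_i$. The different
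is integral, because $K_{\mathcal{Y}}+X_0$ is Cartier, and it vanishes
where $X_0$ is smooth. So (1) follows from Lemma \ref{adj}.

Part (2) follows from \eqref{volgr}, since $\gr$ is reduced. Finally,
the completion of $\cO_{\mathcal{X},o}$ is a domain of dimension $n+1$.
By \cite[XIII, 2.1]{SGA2}, its hypersurface section $t=0$ is connected
in dimension $n-1$. This gives (3).
\end{proof}

We now study the fibers of homogeneous functions on a canonical cone.
Let $x_1,\ldots,x_j\in R$ be algebraically independent and homogeneous,
of degrees $w_1,\ldots,w_j$, where $1\leqslant j<n$. Let $F$ be a
component of a general fiber of $(x_1,\ldots,x_j):Z\to\mathbb{A}^j$, and
let $k=n-j$. Then $F$ is normal and avoids $o$. The form
$\omega_F=\omega/dx_1\wedge\cdots\wedge dx_j$ generates $\cO(K_F+C|_F)$.
Let $\bar F^\nu$ be the normalization of the closure
$\bar F\subset\bar Z$.

\begin{lemma}\label{fiber}
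Put $b=1+\sum w_i$. There is a projective lc pair $(\Sigma,\Delta)$,
birational to $F$ and with $\Delta=\sum\Delta_i$ reduced, such that
$P=\dvs(\omega_F)+\Delta$ is ample and equals $\sum e_i\Delta_i$ with
integers $e_i\geqslant0$. It has the following properties.
\begin{enumerate}
\item $P^{k-1}\cdot\Delta_i\geqslant v_k$ for all $i$. In particular
$P^k\geqslant v_k$.
\item $P^k\leqslant b^kL^k\cdot\bar F$. If equality holds, then
$\Sigma=\bar F^\nu$ and $P=bL$.
\item If $C=0$ and $Z\setminus o$ is klt, then $\omega_F$ is holomorphic
on smooth projective models of $F$, so all $e_i\geqslant1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a log resolution of $(\bar Z,\bar C+H)$ on which the $x_i$ are
morphisms to $\PP^1$. Give it the reduced boundary formed by the strict
transform of $\bar C+H$ and all exceptional divisors. Let $W$ be the
strict transform of $\bar F$, let $E_W$ be the restriction of this
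boundary, and let $G=\dvs(\omega_F)+E_W$. By \eqref{compact}, $G-L$ is
the restriction of an exceptional divisor whose coefficients are log
discrepancies. Hence $G\geqslant L$, $G$ is supported on $E_W$, and
over $F$ the divisor $G$ is exceptional. In the situation of (3) we get
$G\geqslant E_W$, so $\omega_F$ is holomorphic.

We claim that $(W,E_W)$ has a log canonical model. Let
$B=E_W-\epsilon G$ with $\epsilon>0$ small and rational, so that
$K_W+B\sim_\Q(1-\epsilon)G$. No stratum of $\lfloor B\rfloor$ lies at
infinity. By Theorem \ref{known}(3), $(W,B)$ has a log canonical model
$(W',B')$ over $\bar F^\nu$. Its lc places are lc places of $(W,B)$, so
none of its lc centers lies at infinity. The pushforward $G'$ of $G$ is
relatively ample and supported at infinity, and $G'\geqslant L$. For
small $\eta>0$, the divisor $L+\eta G'$ is ample and
$2G'\geqslant L+\eta G'$. So the augmented base locus of $G'$ lies at
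infinity, and the claim follows from Theorem \ref{known}(4).

Let $(\Sigma,\Delta)$ be this model, so that $P$ is the pushforward of
$G$. By adjunction, $P^{k-1}\cdot\Delta_i$ is the volume of a standard
pair. This proves (1).

For (2), let $Z=F_0\supset F_1\supset\cdots\supset F_j=F$, where $F_i$
is a component of $F_{i-1}\cap(x_i=\xi_i)$. Put $b_i=1+w_1+\cdots+w_i$
and $B_i=b_iL-\dvs(\omega_{F_i})$ on $\bar F_i^\nu$. We show by
induction that $B_i$ is effective and has coefficient $\geqslant1$ along
every divisor at infinity. For $i=0$ this is \eqref{compact}. The
divisor $D_i=\dvs(x_i-\xi_i)+w_iL$ on $\bar F_{i-1}^\nu$ is effective,
and it contains $F_i$ with coefficient one. Taking the residue of
$\omega_{F_{i-1}}/(x_i-\xi_i)$ shows that $B_i$ is the different of the
pair $(\bar F_{i-1}^\nu,B_{i-1}+D_i)$. A divisor of $\bar F_i^\nu$ at
infinity maps into $\lfloor B_{i-1}\rfloor$, so Lemma \ref{adj}(2)
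completes the induction.

It follows that the pushforward of $G$ to $\bar F^\nu$ is at most $bL$.
So $H^0(W,mG)\subset H^0(\bar F^\nu,mbL)$ for divisible $m$, and
$P\leqslant bL$ on a common resolution. This gives the inequality. In
case of equality, $P=bL$ by Theorem \ref{known}(2), and the two ample
models coincide.
\end{proof}

The \textbf{rank} of a subspace $U\subset R$ is the transcendence
degree of $\C[U]$.

\begin{proposition}\label{count}
Let $Z$ be a canonical cone of dimension $n\geqslant2$, and let
$0\neq x\in R_w$ with $w>0$.
\begin{enumerate}
\item $\Vol(Z)\geqslant v_{n-1}/\bigl(w(1+w)^{n-1}\bigr)$.
\item If $S$ is a nonzero sum of components of $C$ and
$\dvs(x)\geqslant\gamma S$ with $\gamma>0$, then
$w\Vol(Z)\geqslant\gamma L^{n-1}\cdot\bar S\geqslant\gamma v_{n-1}$.
\item If $U\subset R_{\leqslant m}$ is a graded subspace containing
$1$, of dimension $p$ and rank $j\geqslant1$, then
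$$\Vol(Z)\geqslant\frac{(p-j)\,v_{n-j}}{m^j(1+jm)^{n-j}}
\geqslant\frac{(p-1)\,v_{n-j}}{j\,m^j(1+jm)^{n-j}}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), combine $wL^n\geqslant L^{n-1}\cdot\bar F$ with Lemma
\ref{fiber}. The first inequality of (2) is clear. By adjunction, the
normalization of each component of $C$ is a canonical cone of dimension
$n-1$, so the second follows from Lemma \ref{dictionary}.

For (3), resolve the map $\bar Z\dashrightarrow\PP^{p-1}$ given by $U$,
and let $M\leqslant mL$ be the moving part. The image is nondegenerate
of dimension $j$, so it has degree at least $p-j$. If $\bar F$ is a
component of a general fiber, then
$$m^jL^n\geqslant M^j\cdot L^{n-j}\geqslant(p-j)\,L^{n-j}\cdot\bar F.$$
This suffices if $j=n$. If $j<n$, we apply Lemma \ref{fiber} to $j$
algebraically independent homogeneous elements of $U$. Finally,
$j(p-j)-(p-1)=(j-1)(p-j-1)\geqslant0$.
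\end{proof}

\begin{corollary}\label{pluri}
Let $(X,0)$ be an isolated Gorenstein singularity of dimension $n$, and
let $C_n=\max_{1\leqslant j\leqslant n}j(j+1)^{n-j}/v_{n-j}$. Then
$\delta_m\leqslant1+C_nm^n\Vol(X,0)$ for all $m\geqslant1$. If
$\delta_m\geqslant2$, then
$\Vol(X,0)\geqslant v_{n-1}/\bigl(m(m+1)^{n-1}\bigr)$.
\end{corollary}

\begin{proof}
We may assume that $X$ is not lc. Let $p_i$ be the dimension of the
image of $\gr_{\leqslant m}$ on $Z_i$. Then
$\delta_m-1\leqslant\sum(p_i-1)$. Apply parts (3) and (1) of Proposition
\ref{count} to the cones with $p_i\geqslant2$.
\end{proof}

\section{Cones of Small Volume}

In this section we compute $v_3$ and study equality in Proposition
\ref{count}(1). Consider the statement
\begin{itemize}
\item[$(*)_k$] every standard pair of dimension $k-1$ and volume $v_k$
is klt and has log canonical ring $\Lambda_k$.
\end{itemize}
We have seen that $(*)_2$ holds.

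\begin{lemma}\label{equality}
Let $n\geqslant3$ and assume $(*)_{n-1}$. If equality holds in
Proposition \ref{count}(1), then $C=0$ and
$R=\C[x_0,\ldots,x_{n-1},x]/(h)$. Here $\deg x_i=(1+w)N_{n-1}/s_i$, the
polynomial $h$ is homogeneous, and $h\equiv\sum x_i^{s_i}\pmod x$.
\end{lemma}

\begin{proof}
Equality forces $F=(x=1)$ to be irreducible. In the notation of Lemma
\ref{fiber}, it also forces $\Sigma=\bar F^\nu$, $P=(1+w)L$ and
$P^{n-1}=v_{n-1}$. So $P$ is a single component of $\Delta$, and
adjunction to it gives a standard pair of volume $v_{n-1}$. This pair is
klt, so $(\Sigma,\Delta)$ is plt near the ample divisor $P$. Hence
$\Delta=P$ is normal, $K_\Sigma\sim0$ and $F=\Sigma\setminus\Delta$.

The sheaves $\cO_\Sigma(m\Delta)$ are Cohen--Macaulay near $\Delta$ by
\cite[Corollary 5.25]{KM}. So we have exact sequences
$$0\to\cO_\Sigma((m-1)\Delta)\to\cO_\Sigma(m\Delta)\to
\cO_\Delta(\lfloor m(K_\Delta+\Diff)\rfloor)\to0.$$
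For $m\geqslant2$ they are exact on global sections, by Theorem
\ref{known}(1). The ring $\Lambda_{n-1}$ is zero in degree one. Thus the
graded ring of $\cO(F)$ for the pole order along $\Delta$ is
$\Lambda_{n-1}$.

The different $B_1$ in the proof of Lemma \ref{fiber} now equals
$\Delta$. By inversion of adjunction, $(\bar Z,\bar C+H+\bar F)$ is lc
near $\bar F$. Pulling back to $Z\times\mathbb{A}^1$ and restricting to
$t=0$, we see that $\dvs(x)$ is reduced. Let $R'=R[t]/(x-t^{aw})$. Then
$t$ is a nonzerodivisor in $R'$, the quotient $R'/(t)=R/(x)$ is reduced,
and $R'[1/t]=\cO(F)[t^{\pm1}]$ is normal. So $R'$ is normal, and
$R'_d=H^0(\Sigma,\lfloor dL\rfloor)$. As $\Delta=(1+w)L$, we conclude
that $R/(x)$ is $\Lambda_{n-1}$ with its degrees multiplied by $1+w$.

Lifting generators gives the presentation of $R$. The residue form of
the hypersurface $h=0$ generates $\cO(K_Z)$ and has degree
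$$(1+w)(N_{n-1}-1)+w-(1+w)N_{n-1}=-1.$$
Its quotient by $\omega$ is an equation of $C$ of degree zero, so $C=0$.
\end{proof}

\begin{theorem}\label{surfaces}
We have $v_3=1/1806^2$, and $(*)_3$ holds.
\end{theorem}

\begin{proof}
The cone $\Spec\Lambda_3$ shows that $v_3\leqslant1806^{-2}$. Let
$(V,D)$ be a standard surface of volume $v_3$.

First, we show that $(V,D)$ is klt. On a log resolution, take the strict
transform of $D$ plus the reduced exceptional divisor, and replace each
coefficient $1$ by $1-1/m$ with $m\gg0$. The log canonical model of this
pair is a klt standard pair. Its volume is at most $v_3$, hence equal to
$v_3$. By Theorem \ref{known}(2), it is $(V,D)$.

Let $Z=\Spec R$ be the cone of $(V,D)$, and let $x\in R_w$ be a nonzero
element of least positive degree. Put $F=(x=1)$. The map
$F\times\Gm\to Z$, $(y,\tau)\mapsto\tau y$, is the $\mu_w$-cover
$\tau^w=x$ of the open set $x\neq0$. Since $R$ is normal and $w$ is
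minimal, $x$ is not a proper power in the function field. So $F$ is
irreducible. Let $W$ be a smooth projective model of $F$. By Lemma
\ref{fiber}(3), $\omega_F$ is holomorphic on $W$. Up to a constant,
$\omega$ pulls back to $\tau^{-1}\omega_F\wedge d\tau/\tau$. So $\mu_w$
acts on $\omega_F$ by a faithful character.

Next, we show that $\mu_w$ acts on all of $H^0(K_W)$ by this character.
An eigenform $\eta\neq0$ can be written as $g|_F\,\omega_F$, with
$g\in R[1/x]$ homogeneous of degree $d\in\{1,\ldots,w\}$. Then $g\omega$
pulls back to a constant multiple of $\tau^{d-1}\eta\wedge d\tau/\tau$.
Let $S$ be a component of $\dvs(x)$, and extend $\ord_S$ to a valuation
$v$ of $\C(W)(\tau)$. We have $v(\tau)>0$. Also $v$ is not the
$\tau$-adic valuation, whose center on $Z$ is $o$. As
$(W\times\PP^1,W\times\{0,\infty\})$ is plt, $g\omega$ has positive log
order along $v$, hence along $S$. So $g\in R$, and $d=w$ by minimality.
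Thus $g|_F$ is invariant, as required.

Let $T\subset H^2(W,\Q)$ be the smallest rational Hodge substructure
containing $H^{2,0}$. It is a birational invariant. By the last
paragraph, it is a vector space over the $w$-th cyclotomic field, of
dimension at least $p_g(W)\geqslant1$. On the minimal model of $W$,
Noether's formula gives $b_2=12p_g(W)+10-8q-K^2$. With $\varphi$ the
Euler function, we get
\begin{equation}\label{euler}
\varphi(w)\,p_g(W)\leqslant\dim_\Q T\leqslant12p_g(W)+9.
\end{equation}
Hence $\varphi(w)\leqslant21$, and so $w\leqslant66$.

Let $(\Sigma,\Delta)$ and $P=\sum e_i\Delta_i$ be as in Lemma
\ref{fiber}, so that $v_3\geqslant P^2/\bigl(w(w+1)^2\bigr)$. Since
$$11\cdot66\cdot67^2=3259014<3261636=1806^2,$$
we have $\sum e_i\,P\cdot\Delta_i=P^2<1/11$, with all $e_i\geqslant1$.
Therefore each $(\Delta_i^\nu,\Diff)$ is $\PP^1$ with three points of
coefficients $1-1/m_l<1$, and $(\Sigma,\Delta)$ is plt near $\Delta$.
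As $\Delta$ supports an ample divisor, it is connected, hence
irreducible. Write $P=e\Delta$.

At each of the three points, $(\Sigma,\Delta)$ is the quotient of
$(\C^2,(y=0))$ by $\mu_{m_l}$, which acts faithfully on both coordinates
$y$ and $z$. There $\omega_F$ pulls back to a unit times
$y^{e-1}dy\wedge dz$. This form is invariant, so $e$ is prime to $m_l$.
Suppose that $e\geqslant2$. Then $P\cdot\Delta<1/22$, so the orders are
$(2,3,7)$ or $(2,3,8)$. This forces $e\geqslant5$ and
$P^2\geqslant5/42>1/11$, a contradiction.

So $e=1$, and $\omega_F$ trivializes $K_\Sigma$. As $\omega_F$ is
holomorphic on a resolution, $\Sigma$ has Du Val singularities. Its
minimal resolution has trivial canonical class, hence $b_2\leqslant22$.
The three points have type $A_{m_l-1}$, and $m_1+m_2+m_3\geqslant10$
because $\sum 1/m_l<1$. So the Picard number is at least $8$, and
$\dim_\Q T\leqslant14$. Now \eqref{euler} gives
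$\varphi(w)\leqslant14$, so $w\leqslant42$. By Proposition
\ref{count}(1),
$$v_3\geqslant\frac{1}{42\,w(w+1)^2}\geqslant\frac1{1806^2}.$$

Both inequalities are thus equalities, and Lemma \ref{equality} applies
with $w=42$. As $2,3,7,43$ are pairwise coprime, the only monomial of
degree $\deg h$ divisible by $x$ is $x^{43}$. It occurs in $h$, because
$Z\setminus o$ is lc. Hence $R\cong\Lambda_3$.
\end{proof}

\begin{remark}
By Proposition \ref{degen} and Lemma \ref{dictionary}, a positive volume
of an isolated Gorenstein singularity is at least $v_n$. This is Zhang's
bound, and $\Spec\Lambda_n$ attains it for $n=2,3$. For $n=4$ and
$\delta_{1806}\geqslant2$, Corollary \ref{pluri} gives
$\Vol(X,0)\geqslant N_4^{-3}$, with equality for $\Spec\Lambda_4$.
\end{remark}

\section{The Noether Inequality}

Put $c_2=1$, and for $n\geqslant3$ put
$$c_n=\min\Bigl\{v_{n-1},\ \min_{2\leqslant j\leqslant n}
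\frac{v_{n-j}}{j(j+1)^{n-j}}\Bigr\}.$$
Then $c_3=\min\{\frac1{42},\frac16,\frac13\}=\frac1{42}$. By Theorem
\ref{surfaces},
$c_4=\min\{\frac1{1806^2},\frac1{756},\frac1{12},\frac14\}=\frac1{1806^2}$.

Let $\psi(p)=(p-1)^n/p^{n-1}$ for $p\geqslant1$. With $y=1-1/p$ we have
$\psi'(p)=y^{n-1}(n-(n-1)y)<1$. So
\begin{equation}\label{psi}
\psi(p+q)<\psi(p)+q\quad\text{for }q>0.
\end{equation}
In particular, $\psi(p)<p-1$ for $p>1$.

\begin{lemma}\label{pieces}
Let $Z$ be a canonical cone of dimension $n\geqslant2$, and let
$U\subset R_{\leqslant1}$ be a graded subspace.
\begin{enumerate}
\item Suppose that $1\in U$ and $\dim U=p$. If $n=2$, suppose also that
$U$ has rank at most one. Then $\Vol(Z)\geqslant c_n\psi(p)$. If equality
holds, then $U=\langle1,x,\ldots,x^{p-1}\rangle$ with $\deg x=1/(p-1)$.
\item Suppose that $\dim U=q\geqslant1$, and that $U$ vanishes on a
nonzero sum $S$ of components of $C$. Then $\Vol(Z)\geqslant c_nq$. If
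$n=2$, then moreover $\Vol(Z)\geqslant L\cdot\bar S+q-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $U$ has rank one. The algebraic closure of $\C(U)$ in
$\C(Z)$ has transcendence degree one and carries a nontrivial
$\Gm$-action. So it is $\C(x)$ for a homogeneous $x$ of degree $w>0$. The
space $U$ is spanned by powers of $x$, and $x\in R$ by normality. In (1)
we get $w\leqslant1/(p-1)$, and we apply Proposition \ref{count}(1). In
(2), $U$ contains a power $x^k$ with $k\geqslant q$, and $x$ vanishes on
$S$. Proposition \ref{count}(2) gives
$\Vol(Z)\geqslant qL^{n-1}\cdot\bar S\geqslant qv_{n-1}$, which implies
both assertions.

Suppose now that the rank is at least two and $n\geqslant3$. We apply
Proposition \ref{count}(3) to $U$ in (1), and to $\C\oplus U$ in (2).
This gives $\Vol(Z)\geqslant c_n(p-1)>c_n\psi(p)$ and
$\Vol(Z)\geqslant c_nq$ respectively.

It remains to prove (2) when $n=2$ and $U$ has rank two. Resolve the map
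to $\PP^q$ given by $\C\oplus U$, and let $M\leqslant L$ be the moving
part. The image has degree at least $q-1$, and $S$ is contracted to the
origin. A general $u\in U$ defines a general hyperplane through the
origin. Let $\Gamma$ be the part of its pullback that is not contracted.
Then $\Gamma$ shares no component with $L-M$, so
$L\cdot\Gamma\geqslant M\cdot\Gamma=M^2\geqslant q-1$. The effective
divisor $\dvs(u)+L$ contains $\bar S+\Gamma$. Hence
$L^2\geqslant L\cdot\bar S+q-1\geqslant q$.
\end{proof}

For surfaces, we need one more lemma to cover the case left out of part
(1).

\begin{lemma}\label{mindeg}
Let $Z$ be a canonical cone of dimension two. Let
$U\subset R_{\leqslant1}$ be a graded subspace containing $1$, of
dimension $p$ and rank two. Then $\Vol(Z)\geqslant p-2\geqslant1$. If
$\Vol(Z)<p-1$, then $U$ maps $Z$ birationally to a normal surface, and
the sum $S$ of the non-contracted components of $C$ satisfies
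$L\cdot\bar S\geqslant2$.
\end{lemma}

\begin{proof}
Take a log resolution of $(\bar Z,\bar C+H)$ on which the moving part $M$
of $U$ is free. Then $L^2\geqslant M^2\geqslant p-2$. Suppose that
$L^2<p-1$. Then $M^2=p-2$, so the map is birational onto a surface of
minimal degree in $\PP^{p-1}$. Such a surface is normal, and its general
hyperplane section is rational. So a general member $\Gamma$ of the
system is a smooth rational curve.

As $1\in U$, the fixed part lies at infinity, and $\Gamma$ avoids the
exceptional curves over $Z$. Let $E_\infty$ be the reduced divisor at
infinity, and let $C'$ be the strict transform of $\bar C$. By
\eqref{compact}, $\dvs(\omega)+C'+E_\infty\geqslant E_\infty$ near
$\Gamma$. Hence $C'\cdot\Gamma\geqslant-K\cdot\Gamma=2+\Gamma^2$.
Finally, $L\cdot\bar S\geqslant M\cdot C'=C'\cdot\Gamma$.
\end{proof}

\begin{theorem}\label{main}
Let $(X,0)$ be an isolated Gorenstein singularity of dimension
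$n\geqslant2$ with $p_g\geqslant2$. Then
$\Vol(X,0)\geqslant c_n\psi(p_g)$. The inequality is strict if the
exceptional divisor of the log canonical modification is reducible.
\end{theorem}

\begin{proof}
Since $p_g\geqslant2$, $X$ is not lc. Order the components of $X_0$ as in
Proposition \ref{degen}(3). Let $U_i$ be the image of
$\gr_{\leqslant1}$ on $Z_i$, and let $p_i=\dim U_i$. For $i\geqslant2$,
let $U_i'\subset U_i$ be the image of the elements that vanish on
$X_1\cup\cdots\cup X_{i-1}$, and let $q_i=\dim U_i'$. As $X_0$ is
reduced, \eqref{volgr} gives
$$p_g=p_1+q,\qquad q=\sum_{i\geqslant2}q_i.$$
Each $U_i'$ vanishes on a component of $C_i$. By Lemma \ref{pieces}(2),
$\Vol(Z_i)\geqslant c_nq_i$ for $i\geqslant2$.

Suppose that we can choose $X_1$ with $\Vol(Z_1)\geqslant c_n\psi(p_1)$.
By Lemma \ref{pieces}(1), this is always possible for $n\geqslant3$. Then
$$\Vol(X,0)\geqslant c_n(\psi(p_1)+q)\geqslant c_n\psi(p_g).$$
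Let $r\geqslant2$. If $q=0$, the first inequality is strict, since
$\Vol(Z_2)>0$. If $q>0$, the second is strict by \eqref{psi}.

Otherwise $n=2$, and for every $i$ the space $U_i$ has rank two and
$\Vol(Z_i)<p_i-1$. Let $S$ be the divisor on $Z_r$ given by Lemma
\ref{mindeg}. The map defined by $U_r$ is birational with normal target,
so it is an isomorphism at the generic points of $S$. It factors through
$X_r$, so $X_r$ is smooth at their images. But $X_0$ is singular there.
Hence $r\geqslant2$, and the image of each component of $S$ lies on
another component of $X_0$. So $U_r'$ vanishes on all of $S$.

We deduce that $\Vol(Z_r)\geqslant q_r+1$. This follows from Lemma
\ref{pieces}(2) if $q_r\geqslant1$, and from Lemma \ref{mindeg} if
$q_r=0$. Therefore
$$\Vol(X,0)\geqslant(p_1-2)+q+1=p_g-1>\psi(p_g).\qedhere$$
\end{proof}

\subsection{Extremal singularities}

Fix $p\geqslant2$ and put $N=N_{n-1}$. Give $x_i$ the weight $1/s_i$ for
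$i<n$, and give $x_n$ the weight $1/(pN)$. We say that an isolated
singularity has \textbf{Sylvester type $p$} if its completed local ring
is $\C[[x_0,\ldots,x_n]]/(h+h')$, where:
\begin{enumerate}
\item $h$ is weighted homogeneous of weight $1$, and $(h=0)$ is normal
and lc outside the origin;
\item all monomials of $h'$ have weight $>1$.
\end{enumerate}
The Brieskorn singularity in Theorem \ref{intro2} is of this type.

\begin{theorem}\label{extremal}
A singularity of Sylvester type $p$ and dimension $n\geqslant2$ has
$p_g=p$ and volume $N^{2-n}\psi(p)$. Conversely, for $n=3,4$, an isolated
Gorenstein singularity with $p_g=p\geqslant2$ and volume $c_n\psi(p)$ has
Sylvester type $p$.
\end{theorem}

\begin{proof}
Let $X$ have Sylvester type $p$. By finite determinacy we may assume
that $h'$ is a polynomial. The weight filtration degenerates $X$ to
$(h=0)$. By inversion of adjunction, the total space and this fiber form
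an lc pair near the punctured fiber. The finite quotient in the proof of
Proposition \ref{degen} then shows that the weighted blowup $(Y,E)$ of
$X$ is lc. The residue form $\omega$ has weight
$$\Bigl(1-\frac1N\Bigr)+\frac1{pN}-1=-\frac1d,\qquad
\text{where } d=\frac{pN}{p-1}.$$
So $K_Y+E$ is relatively ample, and $Y$ is the log canonical
modification. Thus $\gr=\C[x_0,\ldots,x_n]/(h)$, with all weights
multiplied by $d$. We have $\deg x_n=1/(p-1)$, and $\deg x_i>1$ for
$i<n$. By \eqref{volgr}, $p_g=p$ and
$$\Vol(X,0)=\frac{d}{\prod\deg x_i}=\frac{pN^2}{d^n}=N^{2-n}\psi(p).$$

For the converse, note that $c_n=v_{n-1}$ and that $(*)_{n-1}$ holds. By
Theorem \ref{main}, $E$ and $X_0$ are irreducible; write $A=a_1E$. Let
$Z=\Spec R$ be the normalization of $X_0$. By Lemma \ref{pieces}(1),
$\gr_{\leqslant1}=\langle1,x,\ldots,x^{p-1}\rangle$ with
$\deg x=1/(p-1)$. Equality then holds in Proposition \ref{count}(1). By
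Lemma \ref{equality}, $C=0$ and $R=\C[x_0,\ldots,x_n]/(h)$, where $x_n=x$
and $h$ is as in condition (1).

We claim that $\gr=R$. The two rings agree in degrees at most $1$. The
variety $X_0\setminus o$ is regular in codimension one because $C=0$,
and it is $S_2$ by Lemma \ref{adj}(3). So it equals $Z\setminus o$. The
description of $\mathcal{Y}$ in Proposition \ref{degen} now gives
$$R_{k/a_1}=H^0\bigl(\cO_Y(-kE)/\cO_Y(-(k+1)E)\bigr).$$
For $k\geqslant a_1$, the divisor $-(k+1)E-(K_Y+E)\sim-(k+1-a_1)E$ is
$f$-ample. By Theorem \ref{known}(1), all of $R_{k/a_1}$ lifts to
$\fa_{k/a_1}$. This proves the claim.

Lift the $x_i$ to $\cO_X$. The resulting filtered map
$\C[[x_0,\ldots,x_n]]\to\widehat{\cO}_{X,0}$ is surjective on graded
rings, with kernel $(h)$. Hence it is surjective, and its kernel is
generated by an element with initial form $h$.
\end{proof}

Since $c_n=N_{n-1}^{2-n}$ for $n=2,3,4$, Theorem \ref{intro2} follows.

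\begin{corollary}
If Koll\'ar's conjecture holds for pairs of dimension at most $n-2$,
then the minimal volume of an $n$-dimensional isolated Gorenstein
singularity with $p_g=p\geqslant2$ is $N_{n-1}^{2-n}(p-1)^n/p^{n-1}$.
\end{corollary}

\begin{proof}
We may assume that $n\geqslant3$. For $2\leqslant j\leqslant n$, the
conjecture gives
$$v_{n-j}/v_{n-1}\geqslant N_{n-1}\geqslant n^{n-1}\geqslant j(j+1)^{n-j}.$$
So $c_n=v_{n-1}=N_{n-1}^{2-n}$, and we apply Theorems \ref{main} and
\ref{extremal}.
\end{proof}

\begin{thebibliography}{Watanabe80}

\bibitem[Birkar12]{Bir} C. Birkar, \textit{Existence of log canonical
flips and a special LMMP}. Publ. Math. IH\'ES \textbf{115} (2012).

\bibitem[BH14]{BH} C. Birkar, Z. Hu, \textit{Log canonical pairs with
good augmented base loci}. Compos. Math. \textbf{150} (2014).

\bibitem[BdFF12]{BdFF} S. Boucksom, T. de Fernex, C. Favre,
\textit{The volume of an isolated singularity}. Duke Math. J.
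\textbf{161} (2012).

\bibitem[CCJ20]{CCJ} J. A. Chen, M. Chen, C. Jiang, \textit{The Noether
inequality for algebraic 3-folds}. Duke Math. J. \textbf{169} (2020).

\bibitem[CJ17]{CJ} M. Chen, Z. Jiang, \textit{A reduction of canonical
stability index of 4 and 5 dimensional projective varieties with large
volume}. Ann. Inst. Fourier \textbf{67} (2017).

\bibitem[Fujino14]{Fuj} O. Fujino, \textit{Fundamental theorems for semi
log canonical pairs}. Algebr. Geom. \textbf{1} (2014).

\bibitem[FKL16]{FKL} M. Fulger, J. Koll\'ar, B. Lehmann, \textit{Volume
and Hilbert function of $\mathbb{R}$-divisors}. Michigan Math. J.
\textbf{65} (2016).

\bibitem[Ganter96]{Gan} F. M. Ganter, \textit{Properties of $-P\cdot P$
for Gorenstein surface singularities}. Math. Z. \textbf{223} (1996).

\bibitem[HMX14]{HMX} C. Hacon, J. M\textsuperscript{c}Kernan, C. Xu,
\textit{ACC for log canonical thresholds}. Ann. of Math. \textbf{180}
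(2014).

\bibitem[HX13]{HX} C. Hacon, C. Xu, \textit{Existence of log canonical
closures}. Invent. Math. \textbf{192} (2013).

\bibitem[Koll\'ar94]{Kol94} J. Koll\'ar, \textit{Log surfaces of general
type; some remarks}. Contemp. Math. \textbf{162} (1994).

\bibitem[Koll\'ar13]{Kol13} J. Koll\'ar, \textit{Singularities of the
minimal model program}. Cambridge Tracts in Mathematics \textbf{200},
2013.

\bibitem[KM98]{KM} J. Koll\'ar, S. Mori, \textit{Birational geometry of
algebraic varieties}. Cambridge Tracts in Mathematics \textbf{134}, 1998.

\bibitem[LS26]{LS} J. Liu, W. Shao, \textit{The minimal volume of normal
stable surface pairs with reduced boundary containing a zero-dimensional
non-klt center}. Preprint, arXiv:2609.27259.

\bibitem[Nikulin79]{Nik} V. V. Nikulin, \textit{Finite groups of
automorphisms of K\"ahlerian K3 surfaces}. Trudy Moskov. Mat. Obshch.
\textbf{38} (1979).

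\bibitem[OX12]{OX} Y. Odaka, C. Xu, \textit{Log-canonical models of
singular pairs and its applications}. Math. Res. Lett. \textbf{19}
(2012).

\bibitem[SGA2]{SGA2} A. Grothendieck, \textit{Cohomologie locale des
faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}.
North-Holland, 1968.

\bibitem[TW89]{TW} M. Tomari, K.-i. Watanabe, \textit{Filtered rings,
filtered blowing-ups and normal two-dimensional singularities with
``star-shaped'' resolution}. Publ. RIMS \textbf{25} (1989).

\bibitem[TW21]{TotW} B. Totaro, C. Wang, \textit{Klt varieties of general
type with small volume}. arXiv:2104.12200.

\bibitem[Wahl90]{Wahl} J. Wahl, \textit{A characteristic number for links
of surface singularities}. J. Amer. Math. Soc. \textbf{3} (1990).

\bibitem[Watanabe80]{Wat} K. Watanabe, \textit{On plurigenera of normal
isolated singularities I}. Math. Ann. \textbf{250} (1980).

\bibitem[Zhang13]{Zha} Y. Zhang, \textit{On the volume of isolated
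singularities}. arXiv:1301.6121.

\end{thebibliography}
\end{document}
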